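\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}
\title{\sc Local limit theorems for longest common subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_n$ be the length of a longest common subsequence of two independent random words of length~$n$. We prove a local central limit theorem for $L_n$ when the letters are uniform on any sufficiently large fixed alphabet. For every non-degenerate letter distribution on a finite alphabet, we show that the point probabilities of $L_n$ have exact order $n^{-1/2}$ throughout the central range, and that $L_n$ is asymptotically invariant under a unit shift. The proofs combine a bounded size biased coupling with a smoothness estimate.
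\end{abstract}

\section{Introduction}

A sum $W$ of $n$ independent copies of an aperiodic integer valued random variable with finite variance obeys the local central limit theorem (LCLT)
\begin{equation}\label{lclt}
 \sup_{x\in\mathbb Z}\Bigl|\sigma\,\PP[W=x]-\varphi\Bigl(\frac{x-\E W}{\sigma}\Bigr)\Bigr|\longrightarrow0,
\end{equation}
where $\sigma^2=\Var W$ and $\varphi$ is the standard normal density; see \cite{Pet}. Barbour, Braunsteins and Ross \cite{BBR}, building on \cite{McDon,RR,BRR}, prove such statements for occupancy counts from two ingredients. One is a bounded size biased coupling whose conditional mean increment is concentrated. The other is an estimate showing that the distribution is smooth. We carry this scheme over to the value of an optimization problem.

Let $X=X_1\cdots X_n$ and $Y=Y_1\cdots Y_n$ be words whose letters are independent, with a common distribution $\mu$ supported on exactly $k\ge2$ letters. Write $\lambda(w,u)$ for the length of a longest common subsequence of words $w$ and $u$, and set
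\[
 L_n:=\lambda(X,Y).
\]
Chv\'atal and Sankoff \cite{CS} showed that $\E L_n=\gamma n+o(n)$, and Steele \cite{St} showed that $\Var L_n=O(n)$. The distribution has been much harder to describe, and Bukh and Cox \cite{BC} list its approximate normality among three basic open problems. We know of no local limit theorem for any~$\mu$, nor of a proof that $L_n$ is even with probability tending to~$1/2$.

We prove \eqref{lclt} for $L_n$ when $\mu$ is uniform and $k$ is large. For every $\mu$, we determine the central point probabilities up to constant factors, and prove equidistribution modulo every integer. We do not obtain \eqref{lclt} itself for small alphabets; Remark~\ref{short} says what is missing.

Neither ingredient is available in the usual way. Smoothness normally comes from many independent local switches, each altering the variable by one. For $L_n$, the effect of a switch depends on the optimal alignment, and the other switches move that alignment. We use switches that raise $L_n$ by one while leaving a canonical optimal alignment in place. They distort the law of the words, and the point is that some of them distort it by an arbitrarily small factor.

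For the coupling, we exchange one long word for another in a single block of~$X$. The change in $L_n$ is again decided globally, because an optimal alignment may travel far to find a part of $Y$ that suits an unusual block. Most of the paper is spent showing that this rarely happens. Once it is excluded, suitably chosen periodic words give an increment that is essentially deterministic.

Section~\ref{stein} gives a general criterion, and Section~\ref{apps} states the results for~$L_n$. These are proved in Section~\ref{proofs}. The criterion is proved in Section~\ref{genproof}, and Section~\ref{curve} contains the facts that we need about the mean.

\section{Stein's method}\label{stein}

In this section, $L=L_n$ may be any integer valued function of $(X,Y)$ that changes by at most one when a letter is changed. Write $p_n(x):=\PP[L_n=x]$, and let $\mu(w)$ be the product of the probabilities of the letters of a word~$w$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-C})$ for every~$C$. Constants may depend on~$\mu$.

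\subsection{Bounded size biased couplings}

Fix distinct words $w,w'$ of length $\ell$, and cut $X$ into $q=\lfloor n/\ell\rfloor$ blocks $X^{(i)}$ of length $\ell$ and a remainder. Let $N_w$ count the blocks equal to~$w$. If $X^{(i)}=w$, let $D_i$ be the change in $L$ when this block is replaced by $w'$, so that $|D_i|\le\ell$. The replacement turns the law conditioned on $X^{(i)}=w$ into the law conditioned on $X^{(i)}=w'$. It therefore couples the laws size biased by $N_w$ and by $N_{w'}$, and for every function $f$,
\begin{equation}\label{identity}
 \E[Zf(L)]=\frac1{\mu(w)}\,\E\sum_{i\colon X^{(i)}=w}\{f(L+D_i)-f(L)\},
 \qquad Z:=\frac{N_{w'}}{\mu(w')}-\frac{N_w}{\mu(w)}.
\end{equation}
We say that the exchange $w\to w'$ has \emph{drift at least} $\kappa$ if, w.o.p.,
\[
 \sum_{i\colon X^{(i)}=w}D_i\ \ge\ \kappa N_w .
\]

\subsection{Stein's method for LCLTs}

The smoothness condition that we use is one-sided: for every $\eps>0$, uniformly in $x$,
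\begin{equation}\label{smooth}
 p_n(x)\le e^\eps p_n(x+1)+o(n^{-1/2}).
\end{equation}

\begin{theorem}\label{general}
Suppose that \eqref{smooth} holds, and that some exchange has drift at least $\kappa>0$. Then there is a constant $C$, and for each $A>0$ a constant $c>0$, such that for all large~$n$,
\begin{equation}\label{twosided}
 \sup_xp_n(x)\le\frac C{\sqrt n},\qquad \min_{|x-\E L_n|\le A\sqrt n}p_n(x)\ge\frac c{\sqrt n}.
\end{equation}
Suppose also that, for every $\eps>0$, there are $w,w'$ and $\kappa>0$ such that $w\to w'$ has drift at least $\kappa$ and $w'\to w$ has drift at least $-(1+\eps)\kappa$. Then
\begin{equation}\label{equi}
 \lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_{|x-y|\le\delta\sqrt n}\sqrt n\,|p_n(x)-p_n(y)|=0 .
\end{equation}
\end{theorem}

The second hypothesis takes the place of the concentration of the mean increment in \cite{BBR}. That a bounded modification with positive drift spreads out a distribution is the idea behind \cite{LM}; see also \cite{FKS}.

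\section{Applications}\label{apps}

From now on, $L_n=\lambda(X,Y)$.

\subsection{Arbitrary letter distributions}

Waterman \cite{Wat} conjectured that $\Var L_n$ has order~$n$. Lember and Matzinger \cite{LM} and Houdr\'e and Ma \cite{HMa} proved this when one letter has probability close to~$1$. Amsalu, Houdr\'e and Matzinger \cite{AHM} studied uniform words to which long constant blocks have been added. We also use long constant blocks, but only those that occur naturally. The next two theorems concern individual values of~$L_n$.

\begin{theorem}\label{thmS}
For every $\mu$ and $\eps>0$, there is $c>0$ such that, for all large $n$ and all $x$,
\[
 p_n(x)\le e^\eps p_n(x+1)+e^{-cn}.
\]
In particular, the total variation distance between $L_n$ and $L_n+1$ tends to zero, and $L_n$ is asymptotically uniform modulo any fixed integer.
\end{theorem}

\begin{theorem}\label{thmB}
For every $\mu$, the two-sided estimate \eqref{twosided} holds.
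\end{theorem}

The upper bound in \eqref{twosided} implies that $\Var L_n\ge cn$. This is the hypothesis of the following theorem of Houdr\'e and I\c slak \cite[Theorem~1.1]{HI}: if $\Var L_n\ge cn$ for some $c>0$ and all $n$, then $(L_n-\E L_n)/\sqrt{\Var L_n}$ converges in distribution to the standard normal law.

\subsection{Large alphabets}

\begin{theorem}\label{thmL}
There is $k_0$ such that, if $\mu$ is uniform on $k\ge k_0$ letters, then \eqref{equi} holds. Consequently, with $\sigma_n^2:=\Var L_n$,
\[
 \sup_{x\in\mathbb Z}\Bigl|\sigma_n\PP[L_n=x]-\varphi\Bigl(\frac{x-\E L_n}{\sigma_n}\Bigr)\Bigr|\longrightarrow0 .
\]
\end{theorem}

We use \cite{HI} only to identify the limit as normal. Theorems \ref{thmS} and~\ref{thmB}, and \eqref{equi}, do not depend on it. Our arguments give no rate of convergence.

\begin{remark}\label{short}
The size of the alphabet is used only to confine the one-sided derivatives of the mean curve $g$, near the relevant slopes, to an interval $[j/2k,j/k]$. For small alphabets we have not excluded a wide corner in~$g$. Such a corner could make the drift of an exchange random.
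\end{remark}

\section{Proofs of the applications}\label{proofs}

\subsection{Paths and windows}

Let $W_a$ and $W'_b$ be independent random words of lengths $a$ and $b$. Define the \emph{mean curve} $g$ by
\[
 G(a,b):=\lim_{t\to\infty}t^{-1}\E\lambda(W_{\lfloor ta\rfloor},W'_{\lfloor tb\rfloor}),\qquad g(s):=G(1,s).
\]
By superadditivity, $G$ exists and is concave. It is also symmetric, homogeneous, nondecreasing and $1$-Lipschitz in each argument. The following lemma is proved in Section~\ref{curve}.

\begin{lemma}\label{mean}
\textup{(i)} We have $g(s)<\min(1,s)$ for $1/k<s<k$, and $g(s)=\min(1,s)$ otherwise. The function $g$ is differentiable at $1/k$ and at~$k$.

\textup{(ii)} $0\le G(a,b)-\E\lambda(W_a,W'_b)\le C(a+b)^{3/4}$.

\textup{(iii)} For uniform letters and fixed $s>0$, $\sqrt k\,g(s)\to2\sqrt s$ as $k\to\infty$.
\end{lemma}

By (i), a supporting line of $g$ at a point of $(1/k,k)$ touches $g$ on a compact subinterval of $(1/k,k)$, its \emph{contact set}. By symmetry, $\gamma(1+s)/2$ is a supporting line at $s=1$. Let $F$ be its contact set. Call $\cK=[s_1,s_4]\subset(1/k,k)$ \emph{admissible} if there are $s_1<s_2<s_3<s_4$ such that $F\subset(s_2,s_3)$ and $g$ is affine on neither $[s_1,s_2]$ nor $[s_3,s_4]$. Admissible intervals exist, again by~(i).

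Let $X$ and $Y$ have lengths $n$ and $b$, where $b=n$ unless stated otherwise. Write $X(i,j]:=X_{i+1}\cdots X_j$. A \emph{path} is a sequence $0=J_0\le\dots\le J_n=b$, and its \emph{score} is
\[
 S(J):=\sum_i\lambda\bigl(X_i,Y(J_{i-1},J_i]\bigr).
\]
The maximal score is $L=\lambda(X,Y)$, and the \emph{cost} of $J$ is $L-S(J)$. In a \emph{window} $(i,i+m]$, the path has \emph{piece} $u=Y(J_i,J_{i+m}]$, \emph{slope} $|u|/m$ and \emph{pair} $(X(i,i+m],u)$.

We often use McDiarmid's inequality \cite{McDi}. It states that a function of $N$ independent variables, each affecting it by at most $c$, exceeds its mean by $t$ with probability at most $\exp(-2t^2/Nc^2)$.

A pair $(w,u)$ with $|w|=m$, or a window having this pair, is \emph{$\eps$-regular} if
\[
 \lambda(w,u)\le G(m,|u|)+\eps m\quad\text{and}\quad \E\lambda(W_r,u)\ge G(r,|u|)-\eps m\ \text{ for all }r\le2m.
\]
There is $\delta>0$ such that, for large $m$ and every $v$,
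\begin{equation}\label{irreg}
 \PP[(W_m,W'_v)\text{ is not $\eps$-regular}]\le e^{-\delta m}.
\end{equation}
For $v\le2km$, this follows from Lemma~\ref{mean}(ii) and McDiarmid's inequality. A longer piece is regular as soon as one of its factors of length $2km$ is.

Now let $\cB$ be a set of pairs with $\PP[(W_m,W'_v)\in\cB]\le p$ for every $v$, and fix $q$ disjoint windows. The pieces of disjoint windows are disjoint, so a union bound over their endpoints gives
\begin{equation}\label{chain}
 \PP[\text{some path has its pair in $\cB$ in $j$ of the windows}]\le\binom qj\binom{b+2j}{2j}p^j .
\end{equation}
The next lemma is a variant of the main result of Houdr\'e and Matzinger \cite{HMz}.

\begin{lemma}\label{typical}
Let $s\in(1/k,k)$, let $\cN$ be an open set containing the contact set of a supporting line at $s$, and let $\eps>0$. There are $\eta,c>0$ such that the following holds with probability at least $1-e^{-cn}$, whenever $m\ge1/\eta$, $n\ge m/\eta$ and $|b/n-s|\le\eta$. For every path of cost at most $\eta n$, and every maximal family of adjacent windows of length $m$, all but a fraction $\eps$ of the windows are $\eps$-regular with slope in~$\cN$.
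\end{lemma}

\begin{proof}
Let $\alpha+\tau t$ be the line. It exceeds $g(t)$ by at least some $d>0$ outside~$\cN$. Fix a small $\eps'\le\eps$, and then a small~$\eta$. By \eqref{irreg} and \eqref{chain}, except with probability $e^{-cn}$, no path has more than $\eps'n/m$ windows in any of the $m$ families that are not $\eps'$-regular. Except with a similar probability, $L\ge\alpha n+\tau b-\eps'n$. If a path of cost at most $\eta n$ has $j$ slopes outside $\cN$, then
\[
 \alpha n+\tau b-(\eps'+\eta)n\le S(J)\le\alpha n+\tau b-jdm+2\eps'n+2m .
\]
Hence $jm/n\le3(\eps'+\eta)/d$, which is as small as we please.
\end{proof}

\subsection{Smoothness}

Here we prove Theorem~\ref{thmS}. The window length $m$ is a large constant. A \emph{cell} is a pair $(w,u)$ with $|w|=m$. It is \emph{raisable} if $|u|\le km$ and $\lambda(w,u)<\min(m,|u|)$.

For each raisable cell, fix an optimal alignment. Form $w^+$ by deleting an unmatched letter of $w$ and inserting a copy of an unmatched letter of $u$, so that
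\[
 \lambda(w^+,u)=\lambda(w,u)+1,\qquad\lambda(w^+,u')\le\lambda(w,u')+1\quad\text{for all }u'.
\]
To \emph{raise} the cell is to replace $w$ by~$w^+$. For a string $\tau$ of cells, $\mu(\tau)$ is the product of the probabilities of all its letters, and its \emph{height} is the total length of its pieces. We write $n_\tau(\Sigma)$ for the number of occurrences of $\tau$ in a string~$\Sigma$.

Cut $X$ into blocks of length $m$ and a remainder. Among the ways of cutting $Y$ into corresponding pieces that maximize the sum of the values of $\lambda$, take the lexicographically first. The resulting string $\Sigma$ is called \emph{canonical}; its final incomplete cell is never counted or raised. It determines $(X,Y)$, and has probability $\mu(\Sigma)$. We need four facts.

\smallskip
(a) Raising a cell of a canonical string gives a canonical string, and increases $L$ by one. Indeed, the chosen cut gains one and no cut gains more, so every new maximizer was already a maximizer.

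(b) A substring of a canonical string is canonical for its own two words. Hence the possible substrings with $M$ cells and height at most $h$ have total $\mu$-mass at most $h+1$.

(c) Let $\cS$ be a finite nonempty set of strings of $M$ cells. The probability that $\Sigma$ has $j\le n$ non-overlapping occurrences of members of $\cS$ is at most
\[
 \binom nj\binom{n+j}j\mu(\cS)^j\le\bigl(2e^2n^2\mu(\cS)/j^2\bigr)^j.
\]
This is the first moment bound for increasing chains, as in \cite{Ham}. So, except with probability $e^{-cn}$, there are at most $M(8n\sqrt{\mu(\cS)}+1)$ occurrences in all.

(d) Let $\tau'$ arise from $\tau$ by raising one cell. Suppose that each string $\Sigma$ in some family divides its mass $\mu(\Sigma)$ evenly among the strings $\Sigma'$ obtained by changing one occurrence of $\tau$ into~$\tau'$. If always $n_{\tau'}(\Sigma')/\mu(\tau')\le Cn_\tau(\Sigma)/\mu(\tau)$, then each $\Sigma'$ receives mass at most $C\mu(\Sigma')$. This is because it has at most $n_{\tau'}(\Sigma')$ predecessors, each of mass $\mu(\Sigma')\mu(\tau)/\mu(\tau')$.
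\smallskip

Enumerate the sets in (c), and enumerate the pairs in (d) as $(\tau_a,\tau'_a)$, $a\ge1$. Call a canonical string \emph{$r$-typical} if at least half of its cells are raisable and the bound in (c) holds for the first $r$ sets. By Lemmas \ref{mean}(i) and~\ref{typical}, we can fix $m$ so that, for each $r$, the string $\Sigma$ is $r$-typical except with exponentially small probability. Fix $\eps>0$, and put
\[
 f_a(\Sigma):=e^\eps\frac{n_{\tau_a}(\Sigma)}{\mu(\tau_a)}-\frac{n_{\tau'_a}(\Sigma)}{\mu(\tau'_a)} .
\]

\begin{lemma}\label{switch}
There is $r$ such that, for $n\ge r$, every $r$-typical string satisfies $\max_{a\le r}f_a(\Sigma)\ge n/r$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $r\to\infty$. The mean height of their cells is bounded. So, along a subsequence, the frequencies of all finite strings converge to a stationary law $\nu$ whose cells have finite mean height. This law charges raisable cells, and by (c),
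\begin{equation}\label{ulam}
 \nu(\cS)\le8mM\sqrt{\mu(\cS)}
\end{equation}
for every finite set $\cS$ of strings of $M$ cells. Put $\rho(\tau):=\nu(\tau)/\mu(\tau)$, and let $e^\beta$ be the infimum of $\rho(\tau'_a)/\rho(\tau_a)$ over all $a$ with $\nu(\tau_a)>0$. By the choice of the counterexamples, $\eps\le\beta<\infty$.

Fix a pair $(\tau,\tau')$ whose ratio is less than $e^{3\beta/2}$, and let $f:=e^{3\beta/2}n_\tau/\mu(\tau)-n_{\tau'}/\mu(\tau')$. On a string of $M$ cells drawn from $\nu$, with $M$ large, $f$ has mean at least $2cM$ and is $O(M)$. Let $\cS_0$ be the set of strings with $f\ge cM$, height at most $CM$ and $\rho\ge M^{-2}$. For large $C$, Markov's inequality and (b) show that $\nu(\cS_0)$ is bounded away from zero. Hence $\mu(\cS_0)\ge c'M^{-2}$, by \eqref{ulam}.

Let $\cS_{j+1}$ consist of the strings obtained from $\cS_j$ by changing one occurrence of $\tau$ into~$\tau'$. Each change alters the counts by $O(1)$. So (d) applies for $j\le\sqrt M$, and gives
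\[
 \mu(\cS_j)\ge c'M^{-2}e^{-3\beta j/2}.
\]
On the other hand, $\rho\ge e^{\beta j}M^{-2}$ on $\cS_j$, by the definition of~$\beta$. Thus $\nu(\cS_j)\ge e^{\beta j}M^{-2}\mu(\cS_j)$, and \eqref{ulam} yields
\[
 \mu(\cS_j)\le64m^2M^6e^{-2\beta j}.
\]
These bounds are incompatible for $j=\lfloor\sqrt M\rfloor$ and large~$M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmS}]
Given an $r$-typical $\Sigma$, choose $a\le r$ with probability $\omega_a(\Sigma)$ proportional to $(f_a(\Sigma)-n/2r)^+$. Then change a uniformly chosen occurrence of $\tau_a$ into~$\tau'_a$. By (a), the result $\Sigma'$ is canonical, and $L$ increases by one.

The normalizing sum of the weights is at least $n/2r$, and a change alters each $f_a$ by $O(1)$. So all predecessors of a given $\Sigma'$ have the same weights up to $O(1/n)$. When $\omega_a(\Sigma)>0$ and $n$ is large, the hypothesis of (d) holds with $C=e^\eps$. Summing over $a$, the string $\Sigma'$ receives mass at most $e^\eps(1+O(1/n))\mu(\Sigma')$. Therefore
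\[
 \PP[L_n=x,\ \Sigma\text{ is $r$-typical}]\le e^{2\eps}p_n(x+1)
\]
for large $n$. This proves the inequality, since $\eps$ is arbitrary. Summing $(p_n(x)-p_n(x+1))^+$ over $0\le x\le n$ gives the remaining assertions.
\end{proof}

\subsection{Cheap gains}\label{cheap}

We next show that a little dependence between two words can increase their common subsequence by a disproportionate amount. Write $H$ for entropy and $I$ for mutual information. For $s\in(1/k,k)$, let
\[
 \chi(s):=\inf\frac{I(W;U)}{\E\lambda(W,U)-ag(s)} .
\]
The infimum is over $a\ge1$ and over couplings of $W\sim\mu^a$ and $U\sim\mu^{\lfloor sa\rfloor}$ for which the denominator, the \emph{gain}, is positive. Making one word a prefix of the other shows that $\chi$ is bounded on compact subsets of $(1/k,k)$.

\begin{lemma}\label{amplify}
Let $\cK\subset(1/k,k)$ be compact, and let $\alpha>\sup_\cK\chi$. There is an open set $\cN$ with $\cK\subset\cN\subset(1/k,k)$ such that, for each small enough $\eta>0$, the following holds for some $c>0$ and all large~$m$. For every integer $v\in m\cN$, there is a coupling $Q$ of $\mu^m$ and $\mu^v$, with mutual information at most $\alpha\eta m$, whose density $R$ with respect to $\mu^m\otimes\mu^v$ is such that
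\[
 \cC:=\bigl\{(w,u)\colon\lambda(w,u)\ge G(m,v)+\eta m,\ \ \tfrac12\alpha\eta m\le\log R(w,u)\le\alpha\eta m\bigr\}
\]
has $Q(\cC)\ge1-e^{-cm}$.
\end{lemma}

\begin{proof}
For $s\in\cK$, take a coupling with parameter $a$, gain $y$ and information $I<\alpha y$. Here $I>0$, since independent words have no gain. Choose $y'<y$ with $\alpha y'/2<I<\alpha y'$.

Suppose that $|v/m-s|<(y-y')/4a$. Let $Q$ consist of $t=\lceil\eta m/y'\rceil$ independent copies of this coupling, followed by independent letters. Align the $t+1$ parts separately. By Lemma~\ref{mean}(ii) and the Lipschitz property of $G$, the mean of the total is at least
\[
 G(m,v)+t(y-2a|v/m-s|)-o(m)\ge G(m,v)+t(y+y')/2-o(m).
\]
Under $Q$, $\log R$ is a sum of $t$ independent bounded terms of mean~$I$. McDiarmid's inequality gives the assertion near $s$, and compactness completes the proof.
\end{proof}

\begin{lemma}\label{zero}
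We have $\chi(s)=0$ for all $s\in(1/k,k)$.
\end{lemma}

\begin{proof}
Let $F'\subset(1/k,k)$ be a contact set, and fix $\alpha>\sup_{F'}\chi$ and $s\in F'$. It is enough to show that $\chi(s)\le0.98\alpha$. We plant the coupling $Q$ at random places along an optimal path. The places can afterwards be recognized, so their entropy pays for part of the planting.

Take $\cN$ and $\eta$ from Lemma~\ref{amplify}, applied to~$F'$. Let $m\to\infty$, and put
\[
 q=\lfloor e^{\alpha\eta m/5}\rfloor,\qquad K=\lfloor q^{4/5}\rfloor,\qquad n=qm,\qquad b=\lfloor sn\rfloor .
\]
Take an optimal path for independent words $X,Y$ of lengths $n,b$. Call a window $((t-1)m,tm]$ \emph{eligible} if it is $(\eta/100)$-regular with slope in~$\cN$. By Lemma~\ref{typical}, at least $q/2$ windows are eligible, except with probability $e^{-cn}$. In the exceptional case, use the path $J_i=\lfloor si\rfloor$ instead, and declare all windows eligible.

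Select $K$ eligible windows uniformly at random. Let $Z$ list them, together with the intervals occupied by their pieces. Attach an independent sample of $Q$ to every interval whose length is in $m\cN$. Overwrite each selected window, and its interval, by the sample attached to that interval, and call the result $(X',Y')$. Since $n^{3/4}=o(Km)$, Lemma~\ref{mean}(ii) gives
\begin{equation}\label{gain}
 \E\lambda(X',Y')\ge ng(s)+(0.99-o(1))K\eta m .
\end{equation}

\emph{Information.} Given $Z$, the samples are independent of the letters that are kept. So the mean relative entropy of the conditional law of $(X',Y')$ with respect to $\mu^{n+b}$ is at most $I(X,Y;Z)+K\alpha\eta m$. It is also at least $I(X';Y')+I(X',Y';Z)$. Hence
\begin{equation}\label{info}
 I(X';Y')\le K\alpha\eta m-H(Z\mid X,Y)+H(Z\mid X',Y').
\end{equation}
Here $H(Z\mid X,Y)\ge K\log(q/2K)=(1/25-o(1))K\alpha\eta m$.

To bound the last term, call a window and an interval with length in $m\cN$ a \emph{hit} if their contents in $(X',Y')$ have $\log R\ge\alpha\eta m/2$. A hit is \emph{false} unless the window is selected and the interval meets the selected interval of that window. We use that $\E R(W_m,u)=1$ for every~$u$.

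If the window is selected and the two intervals are disjoint, then its content has law $\mu^m$ given the content of the interval. If it is not selected, then its content is that of~$X$. In that case the interval meets at most $k^2+2$ selected intervals, so its content is one of $m^{O(1)}$ words, each independent of~$X$. In both cases, Markov's inequality bounds the probability of a false hit by $m^{O(1)}e^{-\alpha\eta m/2}$. There are $q^2m^{O(1)}$ candidates, so with probability $1-o(1)$ there is no false hit.

On that event, each window with a hit is selected, and its interval is determined up to $m^{O(1)}$ choices. The expected number of selected windows without a hit is at most $Ke^{-cm}$. Any entry of $Z$ can be described at a cost of $O(\log n)=O(m)$. Thus $H(Z\mid X',Y')=o(Km)$, and \eqref{info} gives
\begin{equation}\label{info2}
 I(X';Y')\le(24/25+o(1))K\alpha\eta m .
\end{equation}

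\emph{Marginals.} We use Marton's inequality \cite{Mar}: a law with relative entropy $D$ with respect to a product law on $N$ coordinates can be coupled to it with mean Hamming distance at most $\sqrt{ND/2}$.

Let $Z'$ be the set of selected intervals. Given $(X,Y)$, it determines $Z$, so
\[
 I(Y;Z')\le H(Z')-H(Z\mid X,Y)\le\log\binom{(b+1)km}K-K\log\frac q{2K}=O(K\log m).
\]
Condition on $Z'$ and on the letters outside these intervals, where $Y$ and $Y'$ agree. Inside them, $Y'$ has the product law, and the mean relative entropy of $Y$ is at most $I(Y;Z')$. So the law of $Y'$ can be coupled to $\mu^b$ with mean Hamming distance $O(K\sqrt{m\log m})=o(Km)$. The same argument applies to~$X'$.

Apply these two couplings independently, given $(X',Y')$. The resulting words have the exact marginals. They still satisfy \eqref{gain}, and they satisfy \eqref{info2} by data processing. Hence $\chi(s)\le24\alpha/(25\cdot0.99)<0.98\alpha$.
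\end{proof}

\subsection{Paths near a sparse set of marks}

Fix an admissible interval $\cK$ and a constant~$C_0$. The \emph{sites} are the multiples of $\ell$ in $(0,n]$. Mark each with probability $\theta$, independently of everything else, where
\[
 e^{-C_0\ell}\le\theta\le\ell^{-3},\qquad K:=\theta n/\ell .
\]
Statements for large $\ell$ are uniform in $\theta$, and all parameters are held fixed as $n\to\infty$. W.o.p.\ there are $(1+o(1))K$ marks. We show that no path of cost $O(\ell K)$ can behave unusually at many of them.

\begin{lemma}\label{slopes}
There is $\eps_0>0$ such that, for every $\eps>0$, some $\eta>0$ has the following property. Let $m=B\ell$, with $B\ge1/\eta$ an integer and $\theta B\le\eta$. Then, w.o.p., every path of cost at most $\eta mK$ has at most $\eps K$ marks $i$ for which $(i,i+m]$ is $\eps_0$-regular with slope outside~$\cK$.
\end{lemma}

\begin{proof}
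The function $\vartheta(s):=g(s)-sg'(s+)$ is nondecreasing, and $\partial_xG(x,v)=\vartheta(v/x)$ for almost every~$x$. Admissibility gives $s'\in(s_1,s_2)$ and $s''\in(s_3,s_4)$ with $\vartheta(s')<\vartheta(s_2)$ and $\vartheta(s_3)<\vartheta(s'')$.

Choose $\rho>0$ small, and put $r=\ell\lfloor\rho B\rfloor$ and $\cN=(s_2/(1-\rho),s_3/(1+\rho))\supset F$. Integrating $\vartheta$ gives $\eps_0>0$ such that, for large $B$,
\begin{equation}\label{gap}
 G(m',v)-G(m,v)\ge G(m',v^*)-G(m,v^*)+10\eps_0m\qquad\text{for all }v^*\in m'\cN ,
\end{equation}
both when $m'=m+r$ and $v>s_4m$, and when $m'=m-r$ and $v<s_1m$.

Reward a path with $\eps_0m$ for each mark of the kind described in the lemma. Let $\Psi$ be the maximum of score plus rewards. Adding a mark at $i$ increases $\Psi$ by at most $\eps_0m$. It has no effect unless some path within $\eps_0m$ of the maximum would be rewarded at~$i$. We claim that, for small $\eta$, this has probability at most $\eps/4$ on average over $i$, for any marking probability in $[0,\theta]$.

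At the price of a probability $2\theta B$, condition on no marked window overlapping $(i,i+m]$. If the content of this window is replaced by a word $w$ of any length, the maximum becomes
\[
 \Psi(w)=\max_{j\le j'}\{A(j,j')+\lambda(w,Y(j,j'])\},
\]
where $A$ does not depend on~$w$. Let $\phi(t)$ be the mean of $\Psi(W_t)$ over $W_t$ alone. For $t=m$ and $t=m\pm r$, McDiarmid's inequality gives $|\Psi(W_t)-\phi(t)|\le\eps_0m$ with probability close to one.

For $m'=m\pm r$, the variable $\Psi(W_{m'})$ comes from the same marked model with $|X|=n\pm r$, conditioned on no marked window overlapping $(i,i+m']$. The maximizing path in that model has cost $O(\eta n)$. By Lemma~\ref{typical}, with average probability close to one, its window $(i,i+m']$ is $\eps_0$-regular with a piece of length $v^*\in m'\cN$. Using the same piece for $W_m$, we find that
\[
 \phi(m')-\phi(m)\le G(m',v^*)-G(m,v^*)+5\eps_0m .
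\]
Now suppose that, in the original model, a path within $\eps_0m$ of the maximum has an $\eps_0$-regular piece of length $v\notin m\cK$ in $(i,i+m]$. Using this piece for $W_{m'}$ gives
\[
 \phi(m')-\phi(m)\ge G(m',v)-G(m,v)-4\eps_0m .
\]
For one of the two choices of $m'$, this contradicts \eqref{gap}. The claim follows.

Differentiating in the marking probability and integrating from $0$ to $\theta$, we obtain $\E\Psi-\E L\le\eps\eps_0mK/4$. Each letter or mark affects $\Psi$ by $O(m^2)$. So, w.o.p., $\Psi\le L+\eps\eps_0mK/2$. The lemma follows on taking $\eta\le\eps\eps_0/2$.
\end{proof}

Given $B$ and $\eps_1\in(0,\eps_0]$, put $m=B\ell$ and $T=\ell m$. A mark $i$ is \emph{isolated} if $i+T\le n$ and $(i,i+T]$ contains no mark. Its \emph{subwindows} are $(i+(t-1)m,i+tm]$, $1\le t\le\ell$. It is \emph{good} for a path if it is isolated, the slope in $(i,i+T]$ is in $\cK$, and at least $9/10$ of its subwindows are $\eps_1$-regular with slope in~$\cK$.

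\begin{lemma}\label{good}
Given $C$ and $\eps$, there is $B$ such that, for each $\eps_1$ and all large $\ell$, w.o.p.\ every path of cost at most $C\ell K$ has at most $\eps K$ marks that are not good.
\end{lemma}

\begin{proof}
Take $\eta$ from Lemma~\ref{slopes} for $\eps/100$, and take $B\ge(C+1)/\eta$. For large $\ell$, w.o.p.\ at most $\eps K/5$ marks are not isolated.

Let $\cB$ be the set of pairs $(w,u)$ with $|w|=T$ such that either the pair is not $\eps_0$-regular, or $|u|\le kT$ and $u$ can be cut so that $\ell/20$ subwindows are not $\eps_1$-regular. By \eqref{irreg} and \eqref{chain}, $\cB$ has probability at most $e^{-c\ell^2}$ for every length of~$u$. Since $n/K=e^{O(\ell)}$, a second use of \eqref{chain} shows that, w.o.p., no path has its pair in $\cB$ at more than $\eps K/5$ isolated marks.

Finally, apply Lemma~\ref{slopes} with window length $T$, and with window length $m$ to each of the $\ell$ translates of the marks. The first application excludes at most $\eps K/100$ further marks. By the others, at most $\eps K/5$ marks have $\ell/20$ regular subwindows with slope outside~$\cK$.
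\end{proof}

Let $i_1<i_2<\cdots$ be the marks. The \emph{skeleton} of a path is $\bj=(J_{i_a})_a$. Its score $S(\bj)$ is the largest score of a path with this skeleton, and its cost is $L-S(\bj)$.

\begin{lemma}\label{few}
Given $C$ and $\eps$, for all large $\ell$, w.o.p.\ there are at most $e^{\eps\ell K}$ skeletons of cost at most $C\ell K$.
\end{lemma}

\begin{proof}
Put $\beta=\eps/4C$ and $\Phi:=\beta^{-1}\log\sum_\bj e^{\beta S(\bj)}$. Given the letters and marks, draw a skeleton with probability proportional to $e^{\beta S(\bj)}$, and extend it to a maximizing path $J$ by a fixed rule. Write $\langle\cdot\rangle$ for expectation over this draw, and $H$ for its entropy. Then $\Phi\le L+H/\beta$. We show that
\begin{equation}\label{entropy}
 \E H\le\eps\ell K/2 .
\end{equation}
This suffices. A letter affects $\Phi$ by at most one, and a mark by $O(\log n)$. So, w.o.p., $\beta(\Phi-L)\le3\eps\ell K/4$, and the required number is at most $\exp\{\beta(\Phi-L)+\beta C\ell K\}$.

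\emph{Step 1: reduction.} Put $d=n/K$, $J_{i_0}=0$ and $\Delta_a=J_{i_a}-J_{i_{a-1}}$. Let $\pi_a$ be the conditional probability of the drawn value of $J_{i_a}$, given $J_{i_{a-1}}$. Call mark $a$ \emph{diffuse} if $\pi_a\le e^{-\eps\ell/4}$.

We have $H\le\sum_a\langle\log(1/\pi_a)\rangle$. If $\varrho$ is the geometric law with mean $d$, then $\langle\varrho(\Delta_a)/\pi_a\rangle\le1$ and $\log(1/\varrho(\Delta_a))\le\log(d+1)+\Delta_a/d$. Since $\sum_a\Delta_a\le n$, it follows that
\[
 \E H\le\eps\ell K/4+O(K)+\log(d+1)\,\E\langle\text{number of diffuse marks}\rangle .
\]
Here $\log(d+1)\le(C_0+1)\ell$. It is therefore enough to show that, for any $\delta>0$ and all large $\ell$, the expected number of diffuse marks is at most $5\delta K$.

W.o.p.\ there are $e^{O(\ell K)}$ skeletons. Hence the drawn path has cost at most $C_1\ell K$ w.o.p., for a constant $C_1$ depending on $\beta$ and~$C_0$. Take $B$ from Lemma~\ref{good} for $C_1$ and~$\delta$. By Lemma~\ref{zero}, we may apply Lemma~\ref{amplify} to $\cK$ with $\alpha=\beta/4$. Choose $\eta$ there so small that $\eps_1:=\eta/8\le\eps_0$ and $\alpha\eta B\le\eps/9$. Put
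\[
 N:=\lceil e^{\eps\ell/8}\rceil,\qquad\sigma:=e^{-\eta^2m/8},
\]
so that $R\le N/2$ on $\cC$ for large~$\ell$. Say that $\cV$, a set of words of length $m$, \emph{absorbs} a word $u$ if $\mu(\cV)\le\sigma$, $|u|\in m\cK$ and
\[
 Q\bigl[(W,U)\in\cC,\ W\notin\cV\bigm|U=u\bigr]\le1/4 .
\]

\emph{Step 2: most pieces are absorbed.} Fix subwindow $t$ of an isolated mark~$a$. Let $\cV_{a,t}$ be the set of words whose substitution into this subwindow would increase $\Phi$ by at least $\eta m/2$. Condition on everything outside the subwindow. By McDiarmid's inequality, except with probability $\sigma$, the value of $\Phi$ is at least its conditional mean minus $\eta m/4$. In that case, by the same inequality, $\mu(\cV_{a,t})\le\sigma$.

Let $U$ be the drawn piece in the subwindow, and let $E$ be the event that the subwindow is $\eps_1$-regular with slope in~$\cK$. On $E\cap\{(w,U)\in\cC\}$, substituting $w$ raises the score of the drawn skeleton by at least $7\eta m/8$. Hence
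\[
 \bigl\langle\mathbf 1_E\mathbf 1_\cC(w,U)\bigr\rangle\le e^{-3\beta\eta m/8}\qquad\text{for }w\notin\cV_{a,t}.
\]
Since $R\le e^{\beta\eta m/4}$ on $\cC$, summing over $w$ gives
\[
 \bigl\langle\mathbf 1_E\,Q[\cC,\ W\notin\cV_{a,t}\mid U]\bigr\rangle\le e^{-\beta\eta m/8}.
\]
Thus, apart from an expected number $e^{-c\ell}K$ of marks, each good mark $a$ has its piece absorbed by $\cV_{a,t}$ for at least $4/5$ of the values of~$t$.

\emph{Step 3: one set cannot absorb many independent words.} This is a soft covering estimate, in the spirit of \cite{Wyn}. Let $U_1,\dots,U_{N'}$ be independent random words with fixed lengths in $m\cK$, where $N'\ge N/2$. Put
\[
 h_j(w):=R(w,U_j)\mathbf 1_\cC(w,U_j),\qquad V_j:=\{w\colon h_1(w)+\dots+h_{j-1}(w)>N'\sigma^{-1/2}\}.
\]
Then $\mu(V_j)\le\sigma^{1/2}$. Call $j$ \emph{bad} if $\int_{V_j^c}h_j\,d\mu<3/4$. Given $U_1,\dots,U_{j-1}$, this has probability at most $4(e^{-cm}+\sigma^{1/2})$, because the first marginal of $Q$ is~$\mu^m$.

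Since $h_j\le N'$, we have $\sum_jh_j\mathbf 1_{V_j^c}\le2N'\sigma^{-1/2}$ everywhere. If $\cV$ absorbs every $U_j$, then each $j$ that is not bad contributes at least $1/2$ to the integral of this sum over~$\cV$. So at most $4N'\sigma^{1/2}\le N'/2$ indices are not bad. Hence the probability that some set absorbs all the $U_j$ is at most $e^{-c'mN'}$.

Call $j\in[0,n]$ \emph{crowded} if there are sets $\cV_1,\dots,\cV_\ell$ and $N$ disjoint intervals of $Y$ with the following properties. Each interval starts in $[j,j+d/\delta]$, has length at most $kT$, and is cut into $\ell$ pieces, numbered by $t$. At least $4/5$ of the $N\ell$ pieces are absorbed by the corresponding~$\cV_t$.

There are $e^{O(N\ell\log\ell)}$ choices for the intervals, the cuts and the absorbed pieces. For each choice, at least half of the values of $t$ have $N/2$ or more absorbed pieces, and all the pieces are independent. As $m\ge\ell$, it follows that $j$ is crowded with probability at most $e^{-N}$, for large~$\ell$.

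\emph{Step 4: counting diffuse marks.} The values of $J$ at distinct good marks are distinct, and the expected number of crowded $j$ is at most $(n+1)e^{-N}$. At most $\delta K$ marks have $\Delta_a>d/\delta$. By Lemma~\ref{good} and Step~2, apart from an expected number $7\delta K/2$ of marks, we may thus assume that:
\begin{itemize}
\item marks $a-1$ and $a$ are good, and $J_{i_{a-1}}$ is not crowded;
\item $\Delta_a\le d/\delta$, and at least $4/5$ of the pieces at mark $a$ are absorbed by the~$\cV_{a,t}$.
\end{itemize}
Fix the letters and marks, and condition on $J_{i_{a-1}}=j$. Suppose that, with conditional probability at least $\delta$, mark $a$ is diffuse and these properties hold. Then $J_{i_a}$ takes at least $\delta e^{\eps\ell/4}\ge(kT+1)N$ values on this event. Choosing $N$ of them at mutual distances greater than $kT$ shows that $j$ is crowded, a contradiction. So the conditional probability is less than $\delta$, and the expected number of diffuse marks is at most $5\delta K$.
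\end{proof}

In the next lemma, $Y$ is extended in both directions by independent letters.

\begin{lemma}\label{nosearch}
Given $C$, $\delta$ and $\eps$, the following holds for all large~$\ell$. Let $m,h\le C\ell$, and let $\cB$ be a set of pairs with $\PP[(W_m,W'_{2h})\in\cB]\le e^{-\delta\ell}$. Then, w.o.p., every path of cost at most $C\ell K$ has at most $\eps K$ marks $i$ with
\[
 \bigl(X(i,i+m],\,Y(J_i-h,J_i+h]\bigr)\in\cB .
\]
\end{lemma}

\begin{proof}
Between a good mark and the next mark, the path advances by at least $T/k>2h$ in~$Y$. So, by Lemma~\ref{good}, it is enough to exclude a skeleton $\bj$ of cost at most $C\ell K$, together with a set $I$ of $\lceil\eps K/2\rceil$ marks whose pairs lie in $\cB$ and use disjoint letters.

Condition on the marks, of which there are at most $2K$, and fix $\bj$ and~$I$. Resample the letters of these pairs. This changes the cost of any skeleton by at most $C'\ell K$, and the old pairs are independent of the new configuration.

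Let $E_c$ be the event that at most $e^{\delta\eps\ell K/4}$ skeletons have cost at most $c\ell K$. The probability that $E_{C+2C'}$ holds and $(\bj,I)$ is as described is then at most
\[
 e^{-\delta\eps\ell K/2}\,\PP\bigl[E_{C+C'},\ \bj\text{ has cost at most }(C+C')\ell K\bigr].
\]
The sum over $\bj$ and $I$ is at most $4^Ke^{-\delta\eps\ell K/4}$, which is exponentially small for large~$\ell$. Finally, $E_{C+2C'}$ holds w.o.p., by Lemma~\ref{few}.
\end{proof}

\subsection{The drift of an exchange}

For a word $w$ of length $\ell$, put $G_w(v):=\E\lambda(w,W'_v)$. Let $h_0:=\lceil2\ell/\min_a\mu(a)\rceil$. Greedy embedding shows that $G_w(h_0)\ge\ell-o(\ell)$, uniformly in~$w$. For $m=B\ell$ and an admissible $\cK$, define
\[
 \Gamma(w,w'):=\min_{0\le v\le h_0,\ v'\in m\cK}\ \max_{0\le z\le v+v'}\bigl\{G_{w'}(z)+G(m,v+v'-z)-G_w(v)-G(m,v')\bigr\},
\]
where $v,v',z$ are integers. Note that $|\Gamma|\le\ell$.

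\begin{lemma}\label{drift}
Given $\eps>0$, for each large $B$ and then for all large $\ell$, every exchange $w\to w'$ of words of length $\ell$ has drift at least $\Gamma(w,w')-\eps\ell$.
\end{lemma}

\begin{proof}
Construct $X$ from a random word $X^\circ$ and independent marks with $\theta=\mu(w)$. Set the block ending at each mark equal to~$w$. Resample each other block that equals $w$, conditioned to differ from~$w$. Then $X$ has the correct law, and the marks identify its blocks equal to~$w$. W.o.p., $X$ and $X^\circ$ differ in at most $3K$ blocks. So an optimal path $J$ for $(X,Y)$ has cost at most $6\ell K$ for $(X^\circ,Y)$.

Let $\delta$ be small and $h=2km+h_0$. Let $\cB$ consist of the pairs $(x,y)$, with $|x|=m$ and $|y|=2h$, for which some factor $u$ of $y$ violates one of the following conditions: $(x,u)$ is $\eps_0$-regular, and
\[
 |\lambda(x,u)-G(m,|u|)|,\quad|\lambda(w,u)-G_w(|u|)|,\quad|\lambda(w',u)-G_{w'}(|u|)|\quad\text{are at most }\delta\ell .
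\]
By McDiarmid's inequality, Lemma~\ref{mean}(ii) and \eqref{irreg}, $\cB$ has probability exponentially small in~$\ell$.

Apply Lemmas \ref{nosearch} and~\ref{slopes} to $(X^\circ,Y)$. W.o.p., for all but $3\delta K$ marks $i$, the words $X$ and $X^\circ$ agree on $(i,i+m]$, the pair at $i$ is not in $\cB$, and $v':=J_{i+m}-J_i\in m\cK$. For the last point, note that a pair outside $\cB$ makes the window $\eps_0$-regular, whatever the length of its piece.

At such a mark, let $v:=\min(J_i-J_{i-\ell},h_0)$. The path scores at most $G_w(v)+G(m,v')+2\delta\ell$ in $(i-\ell,i+m]$. Now replace $w$ by $w'$. Align $w'$ with the first $z$ letters of $Y(J_i-v,J_{i+m}]$, and $X(i,i+m]$ with the rest. This scores at least $G_{w'}(z)+G(m,v+v'-z)-2\delta\ell$. Hence $L$ changes by at least $\Gamma(w,w')-4\delta\ell$. At the other marks it changes by at least $-\ell$, and the lemma follows.
\end{proof}

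\begin{proof}[Proof of Theorem~\ref{thmB}]
By Theorems \ref{general} and~\ref{thmS}, we need only find one exchange with positive drift. Let $w$ repeat a least likely letter $\ell$ times, so that $G_w(v)\le\min(\ell,v/k)$. Let $w'$ satisfy $G_{w'}(z)\ge G(\ell,z)-o(\ell)$ for all~$z$. A typical random word does so, by McDiarmid's inequality and Lemma~\ref{mean}(ii).

Take $z=\lfloor(v+v')\ell/(\ell+m)\rfloor$, and write $v=s_0\ell$ and $v'=sm$. Since $G(\ell+m,v+v')\ge G(2\ell,v+s\ell)+(m-\ell)g(s)$, we obtain
\[
 \Gamma(w,w')\ge\ell\min_{s_0,s}\bigl\{2g\bigl(\tfrac{s_0+s}2\bigr)-g(s)-\min(1,s_0/k)\bigr\}-o(\ell).
\]
The minimum is over $s\in\cK$ and over $s_0$ in a fixed compact subset of $[0,\infty)$.

By concavity, the expression in braces is at least $g(s_0)-\min(1,s_0/k)$. This is positive for $0<s_0<k$, and zero otherwise. For $s_0=0$ or $s_0\ge k$, the concavity inequality is strict, since $g$ is not affine between $s_0$ and $s$, by Lemma~\ref{mean}(i). So the minimum is a positive constant, independent of $B$, and Lemma~\ref{drift} applies.
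\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmL}]
Let $j=\lfloor3\sqrt k/2\rfloor$. By Lemma~\ref{mean}(iii) and concavity, for large $k$ the interval $\cK=[0.98,1.02]$ is admissible, and
\begin{equation}\label{prices}
 \text{all one-sided derivatives of $g$ on $[0.95,1.05]$ lie in $[j/2k,\,j/k]$.}
\end{equation}

Let $c_j(a)$ consist of the first $a$ letters of the periodic word $12\cdots j\,12\cdots j\cdots$; such words were analysed in \cite{BC}. A subsequence of $c_j(a)$ has at most $a/j$ non-ascents. A subsequence of a word has no more ascents than the word itself. On average, $W'_v$ has $jv/k$ letters in $\{1,\dots,j\}$, and the word that they form has at most $(j-1)v/2k$ ascents. Hence
\[
 \E\lambda(c_j(a),W'_v)\le\min\Bigl\{\frac{jv}k,\ 1+\frac aj+\frac{(j-1)v}{2k}\Bigr\}.
\]
Apart from the term $1$, the two lines meet at $v_0=2ka/\{j(j+1)\}$. For $v=\lfloor v_0\rfloor$, the letters in $\{1,\dots,j\}$ have $a/j+o(a)$ non-ascents with probability tending to one. So all but $o(a)$ of them embed in $c_j(a)$, and the mean is $jv_0/k-o(a)$.

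Let $w'=c_{j+1}(\ell)$. Let $w$ be $c_j(\lfloor j\ell/(j+2)\rfloor)$, followed by a constant word that brings its length up to~$\ell$. For both periodic words, $v_0$ equals $v^*:=2k\ell/\{(j+1)(j+2)\}$, up to $O(1)$.

The constant word matches on average at most a fraction $1/k\le j/2k$ of any piece. By McDiarmid's inequality, maximizing over the split between the two parts of $w$ adds only $o(\ell)$. Consequently, for $x\in\{w,w'\}$, $v\le h_0$ and $\tau\in[j/2k,j/k]$,
\[
 G_x(v)\le G_x(\lfloor v^*\rfloor)+\tau(v-v^*)+o(\ell),
\]
and moreover
\[
 G_{w'}(\lfloor v^*\rfloor)-G_w(\lfloor v^*\rfloor)=v^*/k+o(\ell).
\]

Take $z=\lfloor v^*\rfloor$ in the definition of~$\Gamma$. For large $B$, \eqref{prices} shows that $G(m,v+v'-z)-G(m,v')=\tau(v-z)$ for some such~$\tau$. Therefore
\[
 \Gamma(w,w')\ge v^*/k-o(\ell),\qquad\Gamma(w',w)\ge-v^*/k-o(\ell).
\]
As $v^*/k$ is a fixed positive multiple of $\ell$, Lemma~\ref{drift} verifies the last hypothesis of Theorem~\ref{general}. This proves \eqref{equi}.

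By Theorem~\ref{thmB} and \cite{St}, $\sigma_n$ has exact order $\sqrt n$. So, by \cite{HI}, the distribution function of the standardized $L_n$ converges uniformly to the normal one. This determines the average of $p_n$ over $[x,x+\delta\sqrt n]$ to within $o(n^{-1/2})$, uniformly in~$x$. Letting $\delta\to0$ and using \eqref{equi} gives the LCLT.
\end{proof}

\section{Proof of Theorem~\ref{general}}\label{genproof}

Fix an exchange with drift at least $\kappa>0$, and let $0<\eps\le1/4$. For $t$ in a bounded range, let $\PP_t$ give the blocks of $X$ the law
\[
 \mu_t:=\mu^\ell+tn^{-1/2}(\delta_{w'}-\delta_w).
\]
Its density $R_t$ with respect to $\PP$ is bounded in $L^2$, so overwhelming events remain overwhelming. Also $R_t^2\le CR_{2t}$.

Identity \eqref{identity} holds under $\PP_t$, with $\mu_t$ in place of~$\mu$. The corresponding variable $Z_t$ satisfies $\E_tZ_t^2=O(n)$, and
\begin{equation}\label{deriv}
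 \frac d{dt}\E_tf(L)=n^{-1/2}\,\E_t[Z_tf(L)] .
\end{equation}

Let $f_x(y):=(1+e^{-(y-x)/h})^{-1}$. Since $|f_x''|\le f_x'/h$, we can fix $h\ge1/\eps$ so that
\[
 |f_x(y+d)-f_x(y)-df_x'(y)|\le\eps\kappa f_x'(y)\qquad\text{for }|d|\le\ell .
\]
Put $\bar p_t(x):=\E_tf_x'(L)$ and $M_t(x):=\E_t[Z_tf_x(L)]$. W.o.p., $N_w=(1+o(1))q\mu(w)$. So \eqref{identity} gives, uniformly in $x$,
\begin{equation}\label{sandwich}
 (1-2\eps)q\kappa\,\bar p_t(x)-o(1)\le M_t(x)\le3q\ell\,\bar p_t(x)+o(1).
\end{equation}
Because $|M_t|=O(\sqrt n)$, it follows that $\bar p_t(x)=O(n^{-1/2})$. Since $p_n(x)\le4h\bar p_0(x)$, this proves the upper bound in \eqref{twosided}. Let $C_*$ denote its constant from now on.

The sum of $f_0'$ over the integers is within $1/4h$ of one. Given $\eps'>0$, choose an integer $H$ such that the terms outside $[-H,H]$ sum to at most~$\eps'$. By \eqref{smooth} and the upper bound, $p_n(y)\le p_n(x)+o(n^{-1/2})$ whenever $y\le x\le y+2H$. Hence
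\begin{equation}\label{unsmooth}
\begin{split}
 \bar p_0(x-H)&\le(1+1/4h)\,p_n(x)+(C_*\eps'+o(1))n^{-1/2},\\
 \bar p_0(x+H)&\ge(1-1/4h-\eps')\,p_n(x)-o(n^{-1/2}).
\end{split}
\end{equation}

For the lower bound, \eqref{identity} and \eqref{deriv} give $\frac d{dt}\E_tL\ge\kappa\sqrt n/4\ell$ for large~$n$. The Efron--Stein inequality gives $\Var_tL\le(\ell+1)n$. So there is $t_0$ such that
\[
 \E_{t_0}f_x(L)-\E_{-t_0}f_x(L)\ge1/2\qquad\text{whenever }|x-\E L|\le(A+1)\sqrt n.
\]
By \eqref{deriv} and \eqref{sandwich}, $\bar p_t(x)\ge cn^{-1/2}$ for some $|t|\le t_0$. The Cauchy--Schwarz inequality gives $\bar p_t(x)^2\le C\bar p_0(x)\bar p_{2t}(x)$, and hence $\bar p_0(x)\ge c'n^{-1/2}$. The first line of \eqref{unsmooth}, with $\eps'$ small, completes the proof of \eqref{twosided}.

For \eqref{equi}, take the exchange provided by the last hypothesis. Reversing it changes $Z$ to $-Z$, so the argument for \eqref{sandwich} also gives $M_0(x)\le(1+3\eps)q\kappa\,\bar p_0(x)+o(1)$. As $\bar p_0\le2C_*n^{-1/2}$, we obtain
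\[
 \Bigl|\bar p_0(x)-\frac{M_0(x)}{q\kappa}\Bigr|\le(6C_*\eps+o(1))n^{-1/2}.
\]
Furthermore,
\[
 |M_0(x)-M_0(y)|^2\le\E Z^2\;\E|f_x(L)-f_y(L)|\le C_\eps\sqrt n\,|x-y| .
\]
Together with \eqref{unsmooth} for $\eps'=\eps$, these bounds show that the upper limit in \eqref{equi} is at most $C\eps+C'_\eps\sqrt\delta$, where $C$ depends only on~$C_*$. Let $\delta\to0$, and then $\eps\to0$.\qed

\section{Bounds for the mean curve}\label{curve}

We prove Lemma~\ref{mean}. Part (ii) is a weak form, for all slopes, of Alexander's bound \cite{Al}. For $s=1$, part (iii) is the theorem of Kiwi, Loebl and Matou\v sek \cite{KLM}, and the proof follows their strategy.

\begin{proof}[Proof of \textup{(i)}]
Embedding a random word greedily into another consumes on average $\sum_a\mu(a)/\mu(a)=k$ letters per letter. Hence $g(s)=1$ for $s\ge k$.

Let $s<k$. A fixed set of $(1-\eps)n$ letters of $X$ embeds into $sn$ letters of $Y$ with probability at most $e^{-cn}$, where $c$ does not depend on the small number~$\eps$. A union bound over these sets gives $g(s)<1$.

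Next let $0$ and $1$ be two letters, and embed $X$ in blocks of length $t+1$. If a block equals $10^t$ and the next $t$ unread letters of $Y$ are $0^t$, match these and drop the~$1$. Otherwise embed the block greedily. In either case, the number of letters read is a stopping time. The special case has some probability $p>0$; it loses one match, and saves at least $t+1$ letters of~$Y$. Hence $g(k-p)\ge1-p/(t+1)$. As $t$ is arbitrary and $g$ is concave, $g'(k)=0$.

The assertions at $1/k$ follow from $g(s)=sg(1/s)$.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
The first inequality is superadditivity. For the second, let $e$ be the least concave majorant of $t\mapsto\E\lambda(W_t,W'_{B-t})$ on $[0,B]$.

Cut an alignment of two words of total length $qB$ into $q$ parts, each of total length~$B$. This loses at most $q$ matches, and there are at most $(B+1)^q$ possible cuts. For each cut, the parts are independent. McDiarmid's inequality and a union bound give, as $q\to\infty$,
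\[
 G(x,B-x)\le e(x)+C\sqrt{B\log B}.
\]
Conversely, $e(x)$ is a convex combination of two values of the original function. Concatenating parts of these two shapes gives
\[
 \E\lambda(W_a,W'_b)\ge\frac{a+b}B\,e\Bigl(\frac{aB}{a+b}\Bigr)-2B .
\]
Take $B=\lceil(a+b)^{2/3}\rceil$.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Let $\Lambda=(\log k)^2$ and $a+b=B=\lfloor\Lambda\sqrt k\rfloor$. The number of pairs of equal letters between $W_a$ and $W'_b$ has mean $ab/k$ and variance at most~$\Lambda^2$. With probability $1-O(\Lambda^3/\sqrt k)$, no two of these pairs share a position. Given this and their number $t$, they form a uniformly random permutation. Its longest increasing subsequence has length $(2+o(1))\sqrt t$ in probability as $t\to\infty$ \cite{VK}. Thus, uniformly in $a$,
\[
 \lambda(W_a,W'_b)=2\sqrt{ab/k}+o(\Lambda)\quad\text{in probability}.
\]
Since $G$ dominates the mean, this proves the lower bound.

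A common subsequence of length $t$ is certified by $2t$ letters. So Talagrand's inequality \cite{Tal} gives $\PP[\lambda\ge M+t]\le2\exp\{-t^2/(8M+8t)\}$, where $M$ is a median of $\lambda=\lambda(W_a,W'_b)$. Hence, for fixed small $\theta>0$,
\[
 \log\E e^{\theta\lambda}\le2\theta\sqrt{ab/k}+C\theta^2\Lambda+o(\Lambda).
\]
Use this in place of McDiarmid's inequality in the cutting argument for~(ii). Since $\sqrt{ab}$ is concave and $\log(B+1)=o(\Lambda)$, we obtain
\[
 G(a,b)\le2\sqrt{ab/k}+C\theta\Lambda+o(\Lambda).
\]
Let $k\to\infty$, and then $\theta\to0$.
\end{proof}

\end{document}
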